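\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{mthm}{Main Theorem}
\newtheorem*{mcor}{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\plog}{\operatorname{polylog} n}
\newcommand{\ov}{\overline}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title[Triply transitive Steiner $t$-designs]
{The Existence of Triply Transitive\\ Steiner $t$-Designs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $t\ge 5$ other than $6$, $8$ and $12$ there are infinitely many non-trivial Steiner $t$-designs with a point $3$-transitive group of automorphisms, namely $PGL(2,q)$. No higher degree of transitivity is possible. We also determine all large $q$ for which $PSL(2,q)$ acts on a $5$-$(q+1,6,1)$ design, so that the examples found by Denniston in 1976 belong to an infinite family. Both results rest on a version of the existence theorem for designs in the presence of a multiply transitive group.
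\end{abstract}

\maketitle

\section{Introduction}

Let $t<k<v$ be positive integers. A \emph{$t$-$(v,k,1)$ design}, or non-trivial \emph{Steiner $t$-design}, consists of a set $X$ of $v$ \emph{points} and a family of $k$-subsets of $X$, the \emph{blocks}, such that every $t$-subset of $X$ lies in exactly one block. An \emph{automorphism} is a permutation of $X$ which preserves the family of blocks. A group of automorphisms is \emph{block-transitive}, \emph{flag-transitive} or \emph{point $m$-transitive} if it has a single orbit on the blocks, on the incident point-block pairs, or on the $m$-tuples of distinct points, respectively.

The classification of the finite simple groups has shown that the strongest of these conditions leave almost no room when $t\ge4$. Kantor~\cite{Kan} determined the point $t$-transitive Steiner $t$-designs. Huber~\cite{Hu05} classified the flag-transitive Steiner $3$-designs; one of the infinite families consists of the spherical geometries, with the $3$-transitive group $PGL(2,q)$. For $t\ge4$ only the Witt designs are flag-transitive (see~\cite{Hu07}), and for $t\ge 6$ no Steiner $t$-design is block-transitive (see~\cite{CP,Hu10,WHL}). These proofs begin by showing that the group is $2$-transitive or $3$-homogeneous on the points. They leave open whether multiple transitivity on the points is by itself an obstacle for large $t$.

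On the side of existence, Denniston~\cite{Den} constructed in 1976 the first Steiner $5$-designs after those of Witt, among them $5$-$(q+1,6,1)$ designs invariant under $PSL(2,q)$ for $q=23,47,83$. A few further values of $q$ have since been settled one at a time (see~\cite{Mil,GGM,LW}). Keevash~\cite{Kee14} proved that Steiner $t$-designs exist for all $t$, and other proofs are given in~\cite{GKLO,DP,Kee24}, but these random constructions provide no automorphisms. As far as we know, only finitely many Steiner $t$-designs with $t\ge4$ and a point $2$-transitive group have been known.

In this article we show that such designs exist for all $t$, and that for almost all $t$ the group can be $3$-transitive. The groups $PGL(2,q)$ and $PSL(2,q)$ always act naturally on the projective line $GF(q)\cup\{\infty\}$. Our result is the following.

\begin{mthm}\leavevmode
\begin{enumerate}
\item[(1)] Let $k>t\ge4$ and $k\equiv t \pmod{24\,(t!)^2}$. Then there are infinitely many primes $q$ for which $PGL(2,q)$ is a group of automorphisms of a $t$-$(q+1,k,1)$ design if and only if $t\notin\{4,6,8,12\}$.

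\medskip

\item[(2)] Let $q$ be a sufficiently large prime power. Then $PSL(2,q)$ is a group of automorphisms of a $5$-$(q+1,6,1)$ design if and only if
\[q\equiv3\pmod 4,\qquad q\not\equiv1\pmod 3,\qquad q\not\equiv4\pmod 5.\]
\end{enumerate}
\end{mthm}

Passing to derived designs for the four exceptional values of $t$, we obtain:

\begin{mcor}
For every $t\ge4$ there are infinitely many non-trivial Steiner $t$-designs with a point $2$-transitive group of automorphisms. If $t\notin\{4,6,8,12\}$, there are infinitely many with a point $3$-transitive group.
\end{mcor}

The degree $3$ is best possible. A $4$-transitive group of degree $v>24$ contains $A_v$, and so acts on no non-trivial Steiner design.

The Main Theorem is deduced from Theorem~\ref{decomp}. For a class of groups which includes $PGL(2,q)$, that theorem turns an integral solution of the Kramer--Mesner equations~\cite{KM} into a true design. Its proof follows the absorption scheme of Delcourt and Postle~\cite{DP} and Keevash~\cite{Kee24}. The central step of~\cite{Kee24} applies random permutations to the points, which destroys invariance under a group; Lemma~\ref{relations} replaces that step. A second difficulty is that $t$-sets with non-trivial stabilizer must lie in symmetric blocks, and these blocks must be chosen compatibly for all stabilizers. This is done in Section~\ref{PGL}, and it is the source of the four exceptions. Part (2) is proved in Section~\ref{PSL}. The proofs are probabilistic, and we make no attempt to estimate how large $q$ must be.

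\section{Definitions and Preliminary Results}\label{prelim}

Let $s>r\ge0$ be fixed integers and $Y$ a set of $n$ points. We write $I+x$ for $I\cup\{x\}$, where it is understood that $x\notin I$. An \emph{edge} is an $r$-subset of $Y$, and a \emph{vector} is a formal integral combination of edges. A set of edges is identified with the sum of its members. For an $s$-set $Q$, let $\partial Q$ be the sum of its edges, and extend $\partial$ linearly. A \emph{packing} is a family of $s$-sets no two of which share an edge.

The \emph{degree} of a set $I$ in a vector is the sum of the coefficients of the edges containing $I$. A vector is \emph{divisible} if, for $0\le i\le r$, the degree of every $i$-set is a multiple of $\binom{s-i}{r-i}$. The \emph{link} of a vector at an $i$-set $I$ is obtained by keeping the edges which contain $I$ and deleting $I$ from them. Links of divisible vectors are divisible for the parameters $(s-i,r-i)$. We put $M=s!$, so that $M$ times any vector is divisible.

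\begin{prop}[Graver and Jurkat~\cite{GJ}, Wilson~\cite{Wi73}]\label{integral}
If $n\ge s+r$, then a vector is divisible if and only if it equals $\partial\Phi$ for an integral combination $\Phi$ of $s$-subsets of $Y$.
\end{prop}

The next result is the case $\delta=1/2$ of~\cite[Thm.\,1.2]{EGJ}.

\begin{prop}[Ehard, Glock and Joos]\label{nibble}
Let $h\ge2$, $\epsilon=1/(100h^2)$, and let $D$ be large. Consider an $h$-uniform hypergraph with degrees at most $D$, codegrees at most $D^{1/2}$ and at most $\exp(D^{\epsilon^2})$ hyperedges. Let at most $\exp(D^{\epsilon^2})$ non-negative weight functions on the hyperedges be given, each with total weight at least $D^{3/2}$ times its maximum. Then some matching carries a proportion $(1\pm D^{-\epsilon})/D$ of the total weight of each of them.
\end{prop}

In asymptotic statements $n$ tends to infinity. \emph{Bounded} means bounded independently of $n$, and $\plog$ stands for $(\log n)^{O(1)}$. An event holds \emph{with high probability} if it fails with probability $n^{-\omega(1)}$, so that polynomially many such events may be assumed to hold together. Besides the inequalities of Chernoff and McDiarmid, we use the following consequence of Freedman's inequality~\cite{Fre}:
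\begin{itemize}
\item[$(*)$] If bounded non-negative random variables are revealed in turn, and the sum of their conditional expectations is always at most $m$, then with high probability their sum is at most $2m+\log^2n$.
\end{itemize}

A \emph{complex} is a non-empty family of subsets of $Y$ of size at most $s$, its \emph{faces}, which is closed under taking subsets. It is \emph{$\varepsilon$-rich} if, for each face $W$ with $|W|<s$, there are at most $\varepsilon n$ points $x$ such that $W+x$ is not a face.

\begin{lem}\label{rich}
There is $\varepsilon=\varepsilon(r,s)>0$ such that the following holds for large $n$. Every divisible vector supported on an $\varepsilon$-rich complex $\Delta$ equals $\partial\Phi$ for an integral combination $\Phi$ of $s$-sets of $\Delta$.
\end{lem}

\begin{proof}
We use induction on $r$. For $r=0$ it is enough that $\Delta$ contains an $s$-set. Let $r\ge1$, let $\varepsilon'=\varepsilon(r-1,s-1)$, and suppose $\varepsilon\le\varepsilon'/4$. Order $Y$ at random, and let $Y_m$ consist of the first $m$ points. The probability that some face $W\subseteq Y_m$ with $|W|<s$ has more than $\varepsilon'(m-1)$ points $x\in Y_m$ with $W+x\notin\Delta$ is at most $(m+1)^se^{-cm}$, where $c=c(\varepsilon',s)>0$. Choose a large constant $m_0$ so that these probabilities sum to less than $1/2$ over $m>m_0$. Then choose $\varepsilon$ so small that, with probability greater than $1/2$, all $s$-subsets of $Y_{m_0}$ are faces. Fix an ordering which is good in both respects.

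For $m>m_0$, the $m$-th point either lies in no face or has an $\varepsilon'$-rich link on $Y_{m-1}$. By induction, we can remove this point from a divisible vector on $Y_m$ by subtracting boundaries of $s$-sets of $\Delta$ within $Y_m$. We arrive at a vector on $Y_{m_0}$, to which Proposition~\ref{integral} applies.
\end{proof}

The following lemma is a form of the absorber construction of Delcourt, Kelly and Postle~\cite{DKP}, which goes back to~\cite{Kee14}. We include a proof because we need the last assertion.

\begin{lem}\label{gadget}
Let $E$ be a divisible set of edges on a point set $W$, where $r\ge1$. Then there are packings $\cP^+$ and $\cP^-$ on a finite set containing $W$ such that $\partial\cP^+=E+\partial\cP^-$, and each of their members meets $W$ in a subset of an edge of $E$.
\end{lem}

\begin{proof}
Add a set $Z$ of $s+r$ new points. Starting with the vector $E$, repeatedly take a maximal set $I$ of the form $e\cap W$ with $e$ in the support. The link at $I$ is a divisible vector on $Z$. By Proposition~\ref{integral} it can be cancelled with $s$-sets $I\cup Z'$, where $Z'\subseteq Z$. In the end $E$ is the boundary of a signed list of $s$-sets, each of which meets $W$ as required. It remains to remove repeated edges.

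Let $p\ge s$ be a prime. On $\{1,\dots,s\}\times GF(p)$, let $\Omega^+$ consist of the graphs of the polynomials of degree less than $r$, and $\Omega^-$ of the graphs of the monic polynomials of degree $r$. These are packings with the same boundary, and a member of $\Omega^+$ meets a member of $\Omega^-$ in at most $r$ points.

For each term $\pm Q$ of the list, take a copy of this configuration with $Q\in\Omega^+$ and all other points new, and replace $Q$ by $\Omega^--(\Omega^+-Q)$. Now every term meets $W\cup Z$ in at most $r$ points, and every edge not contained in $W\cup Z$ lies in at most one term of each sign. For each edge $e\subseteq W\cup Z$, match the negative terms containing $e$ with positive terms containing $e$. One positive term is left over if $e\in E$, and none otherwise.

A matched pair satisfies $Q^+\cap Q^-=e$. Take two copies of the configuration with $Q^+\in\Omega_1^+$ and $Q^-\in\Omega_2^+$. Identify the members of $\Omega_1^-$ and $\Omega_2^-$ which contain $e$, call this set $N$, and let all points outside $Q^+\cup Q^-$ be new. Replace $Q^+-Q^-$ by
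\[(\Omega_1^--N)+(\Omega_2^+-Q^-)-(\Omega_1^+-Q^+)-(\Omega_2^--N).\]
The boundary is unchanged. The new terms of sign $\pm$ form a packing, and on the former points they cover precisely the edges of $Q^\pm$ other than $e$. When all pairs have been replaced, the terms of each sign form a packing. Each replacement only shrinks intersections with $W$, and the claim follows.
\end{proof}

\section{Decompositions with a Prescribed Group of Automorphisms}\label{general}

In this section $s>r\ge1$ and a constant $C$ are fixed. Let a finite group $A$ act on the $n$-set $Y$ so that the following hold.

\begin{itemize}
\item[(A1)] Every $(r-1)$-set has a stabilizer of order at most $C$. Every smaller set $I$ has a stabilizer of order at most $C$ or an orbit of length at least $n^{|I|}/C$.
\item[(A2)] For any $(r-1)$-sets $I,I'$, there are at most $C$ points $x$ such that $g(I+x)=I'+x$ for some $g\in A\setminus\{1\}$.
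\end{itemize}

We write $\ov e$ for the orbit of an edge $e$, and extend this linearly to a map from vectors to the free Abelian group on the orbits of edges. Let $\Lambda$ be the subgroup generated by all $\ov{\partial Q}$. For an invariant set $\Gamma$ of edges, $[\Gamma]$ denotes the set of its orbits, and also their sum.

We shall need two kinds of side conditions. First, each set $J$ with $r<|J|\le s$ carries a set $c(J)$ of at most $C$ \emph{colours}, possibly empty, which depends only on the orbit of $J$. We assume:

\begin{itemize}
\item[(C1)] For each $J$ and each colour $\gamma$, at most $C$ points $x$ have $\gamma\in c(J+x)$.
\item[(C2)] For $J\ne J'$, at most $C$ points $x$ have $c(J+x)\cap c(J'+x)\ne\emptyset$.
\item[(C3)] For $r<j\le s$, each colour belongs to at most $Cn^{j-r-1}$ orbits of $j$-sets.
\end{itemize}

Secondly, an invariant family of sets of sizes $r,\dots,s$ is \emph{forbidden}. We assume:

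\begin{itemize}
\item[(F)] Every edge with non-trivial stabilizer is forbidden. For each $J$, at most $n^{2/3}$ of the sets $J+x$ are forbidden.
\end{itemize}

Finally, at most $n^C$ sets of colours, each of size at most $Cn$, are given as \emph{test sets}.

\begin{thm}\label{decomp}
Let $\Gamma$ be the set of edges which are not forbidden, and suppose that $[\Gamma]\in\Lambda$. If $n$ is large in terms of $r$, $s$ and $C$, then there are $s$-sets $Q_1,\dots,Q_b$ without forbidden subsets such that
\begin{enumerate}
\item[(a)] $\sum_i\ov{\partial Q_i}=[\Gamma]$;
\item[(b)] no colour belongs to $c(J)$ for two different pairs $(i,J)$ with $J\subseteq Q_i$;
\item[(c)] at most $n^{1/2}$ colours of each test set occur on subsets of the $Q_i$.
\end{enumerate}
\end{thm}

By (a), the images of the $Q_i$ under $A$ form a packing with boundary $\Gamma$.

\medskip

We first introduce some notation for the proof. We regard $\ov e$ as the only colour of the edge $e$ and call such colours \emph{primary}. The original colours are \emph{secondary}. By (A1), for an $(r-1)$-set $I$ and an edge $e$ there are at most $rC$ elements $g$ with $I\subseteq ge$. Hence edges have bounded stabilizers. With (A2), it also follows that (C1) and (C2) extend to primary colours, with a larger constant.

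For $r-1\le|J|<s$ we add $\bigcup_xc(J+x)$ to the test sets. It is a \emph{primary test set} if $|J|=r-1$. For a list of edges, the \emph{multiplicity} is the largest number of its members in one orbit, and the \emph{load} is the largest number of its members whose orbits lie in one primary test set. We put
\[\eta=\frac1{1000\cdot4^s},\qquad \theta=n^{-\eta/2^{s+4}}.\]

\begin{lem}\label{typical}
Form $K$ by selecting each orbit of edges, or each orbit in $\Gamma$, independently with probability $\theta$. Let $I_1,\dots,I_a$ be distinct $(r-1)$-sets with $a\le2^s$, and let $Y'\subseteq Y$ with $|Y'|\ge n/2$. With high probability, $(1+o(1))\theta^a|Y'|$ points $x\in Y'$ have $I_j+x\in K$ for all $j$.
\end{lem}

\begin{proof}
For all but $O(n^{2/3})$ points $x$, the edges $I_j+x$ lie in $a$ distinct orbits in $\Gamma$. Only $O(n)$ orbits matter, and each affects boundedly many $x$. Since $\theta^an\ge n^{9/10}$, McDiarmid's inequality gives the claim.
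\end{proof}

A \emph{task} consists of a set $W\subseteq Y$, some edges in $W$ called its \emph{roots}, some new points, and a family of $s$-sets on $W$ and the new points, each meeting $W$ in a subset of a root. All our tasks have bounded size. A \emph{new set} is a subset of one of these $s$-sets which has size at least $r$ and contains a new point. A \emph{placement} is an injection of the new points into $Y\setminus W$, and it \emph{uses} the colours of the new sets. It is \emph{proper} if the new sets are not forbidden and have pairwise disjoint sets of colours.

Let one new point vary while the others stay fixed. Then (C1), (C2) and (F) show that all but a proportion $O(n^{-1/3})$ of the placements are proper. In the same way, if a set of colours meets every test set in at most $m$ elements, then only a proportion $O(m/n)$ of the placements use one of its colours.

\begin{lem}\label{place}
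Let $n^{-1/10}\le\beta\le1$ and $n^{-1/2}\le\lambda\le\beta^2/\log^2n$. Consider a list of tasks whose roots form a list of multiplicity $\mu\le\plog$ and load at most $\lambda n$. For each task let some proper placements be \emph{allowed}, making up a proportion at least $\beta$ of all placements. Then allowed placements can be chosen so that no colour is used twice, at most $\lambda\beta^{-1}n\log n$ colours of each primary test set are used, and at most $n^{1/5}$ colours of each other test set are used.
\end{lem}

\begin{proof}
Treat the tasks in turn, choosing uniformly among the allowed placements which use no earlier colour. Stop if one of the stated bounds is exceeded. Until then, a proportion at least $\beta/2$ of all placements is available. Hence a new set of size $j$ with $i$ points in $W$ is placed on a given $j$-set with conditional probability $O(\beta^{-1}n^{i-j})$.

For an $i$-set $I$, the number of pairs $(g,e)$ with $e$ in the list of roots and $I\subseteq ge$ is $O(\mu n^{r-i})$ if $i\le r$. If $i<r$, it is also $O(\lambda n^{r-i})$. Fix an orbit of $j$-sets and sum over the subsets $I$ of a representative. The conditional probabilities that a new set is placed in this orbit add up to $O(\lambda/\beta)$ if $j=r$, and to $O(\mu\beta^{-1}n^{r-j})$ if $j>r$. By (C3), the sum for one secondary colour is $O(\mu\beta^{-1}n^{-1})$. Test sets have size $O(n)$, so by $(*)$ the process with high probability does not stop early.
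\end{proof}

\begin{rem}\label{secondary}
Suppose that only new sets of size greater than $r$ are considered, so that primary colours are ignored. Then the same proof gives the assertions on secondary colours. It then needs neither (A2), nor the first sentence of (F), nor a bound on the load.
\end{rem}

The next lemma is the main step. It provides a sparse set of edges together with a sparse generating set for the relations between its orbits. Bounding the number of generators by the length of a subgroup chain modulo $M$ is an idea of~\cite{KSS,Kee24}. That argument produces most of the relations. We obtain the others by repeating it at the exceptional sets, in order of increasing size.

\begin{lem}\label{relations}
There are an invariant set $K\subseteq\Gamma$ and a list $\cR$ of divisible vectors with bounded supports such that
\begin{enumerate}
\item[(a)] $K$ satisfies the conclusion of Lemma~\ref{typical} with $Y'=Y$, for all $I_1,\dots,I_a$;
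\item[(b)] the supports of the members of $\cR$ together form a list of multiplicity $\plog$ and load at most $\theta n\plog$;
\item[(c)] every element of $\Lambda$ supported on $[K]$ is congruent modulo $M$ to an integral combination of the $\ov R$ with $R\in\cR$.
\end{enumerate}
\end{lem}

\begin{proof}
At any time, let $H$ be the group generated by the $M\ov e$ for all edges $e$ and by the $\ov R$ for the members $R$ of $\cR$ chosen so far. Put $\varepsilon_{-1}=0$ and $\varepsilon_w=s\varepsilon_{w-1}+2^s\delta$. Here $\delta>0$ is a constant so small that Lemma~\ref{rich} applies to $\varepsilon_s$-rich complexes and $s\varepsilon_s<\min(1/4,1/C)$.

We start with $\Delta=\emptyset$ and proceed in stages $i=0,\dots,r$. Stage $i$ introduces an invariant set $K_i$ of edges and enlarges $\Delta$ to an invariant complex with the following properties.
\begin{enumerate}
\item[(i)] All sets of size at most $i$ are faces. For each face $W$ with $|W|<s$, at most $\varepsilon_{|W|}n$ of the sets $W+x$ are not faces.
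\item[(ii)] Each edge $e\in\Delta$ has been given a vector $\pi(e)$ with bounded support in $K_0\cup\dots\cup K_i$. The vector $\pi(e)-e$ is divisible, and $\ov{\pi(e)}$ depends only on $\ov e$.
\item[(iii)] With $\pi$ extended linearly, $\ov{\pi(\partial Q)}\in H$ for each $s$-set $Q\in\Delta$.
\end{enumerate}

We describe stage $i$. Call a set $W$ with $|W|\le s$ a \emph{candidate} if it contains an $i$-set $I\notin\Delta$ such that all subsets of $W$ not containing $I$ lie in $\Delta$. Then $I=I(W)$ is unique. Every $i$-set outside $\Delta$ is a candidate, and at stage $0$ all sets of size at most $s$ are candidates. If $W$ is a candidate with $|W|<s$, apply (i) to the faces $W\setminus\{y\}$ with $y\in I(W)$. This shows that $W+x$ is a candidate for all but $s\varepsilon_{|W|-1}n$ points $x$.

\smallskip
\emph{Step 1: Extending $\pi$.} Form $K_i$ by selecting each orbit of edges with probability $\theta$. We may assume the conclusion of Lemma~\ref{typical} for $Y'=Y$, and for the sets $Y'$ of points which extend a given candidate to a candidate.

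Let $e$ be a candidate edge, $I=I(e)$ and $a=\binom{s-i}{r-i}-1$. There are $\Omega(\theta^an^{s-r})$ candidate $s$-sets $P\supseteq e$ in which the $a$ edges other than $e$ that contain $I$ lie in $K_i$. For one $e$ in each orbit choose such a set $P(e)$, uniformly and independently. Transport it to each other member of the orbit by some element of $A$. Define
\[\pi(e)=-\sum_{f\supseteq I,\ f\ne e}f-\sum_{f\not\supseteq I}\pi(f),\]
where $f$ runs over the edges of $P(e)$. The edges in the second sum lie in $\Delta$, so this satisfies (ii).

Fix an edge $f$. We count the triples $(I,e,P)$ as above with $f\subseteq P$ and $f\ne e$, adding the points of $P\setminus f$ one at a time. There are $O(\theta^an^{s-r})$ of them with $I\not\subseteq f$, and $O(\theta^{a-1}n^{s-r})$ with $I\subseteq f$. As edges have bounded stabilizers, the expected number of orbits $\ov e$ for which $\ov f$ appears in the second sum is $O(1)$. For the first sum it is $O(\theta^{-1})$. By $(*)$ we may take these numbers to be $O(\log^2n)$ and $O(\theta^{-1})$, for all $\ov f$.

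Say that $\ov e$ \emph{reaches} $\ov f$ if a member of $\ov f$ appears when the recursion for $\pi(e)$ is expanded completely. The recursion has depth at most $r+1$, and therefore
\begin{equation}\label{reach}
\text{each orbit is reached by at most $\theta^{-1}\plog$ orbits.}
\end{equation}

\emph{Step 2: Adding relations.} Call a candidate $s$-set $Q$ \emph{bad} if $\ov{\pi(\partial Q)}\notin H$. Call a set $W$ \emph{heavy} if it lies in more than $\frac12(\delta n/s)^{s-|W|}$ bad sets. Both notions are invariant under $A$. Take in turn one set $I$ from each orbit of $i$-sets outside $\Delta$. As long as $I$ is heavy, choose a bad set $Q\supseteq I$ uniformly at random and append $\pi(\partial Q)$ to $\cR$.

We claim that this happens $O(\theta n^{r-i}/|A_I|)$ times. For $i=0$, each step enlarges a subgroup of $(\mathbb Z/M)^{[K_0]}$, and $K_0$ has $O(\theta n^r/|A|)$ orbits. Let $i\ge1$. By (i), fewer than $n^i/C$ sets of size $i$ lie outside $\Delta$, so $A_I$ is bounded by (A1). Write
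\[\partial Q-\sum_{I\subseteq e\subseteq Q}\partial P(e)=\alpha(Q)+\alpha'(Q),\]
where $\alpha(Q)$ is supported on the edges of $K_i$ containing $I$, and $\alpha'(Q)$ on the edges of $\Delta$. Then $\pi(\partial Q)=\alpha(Q)+\pi(\alpha'(Q))$.

Suppose that a combination $\Phi$ of such sets $Q$ has $\alpha(\Phi)\equiv0\pmod M$. Then $\alpha'(\Phi)$ is divisible, and Lemma~\ref{rich} and (iii) give $\ov{\pi(\partial\Phi)}\in H$. Consequently each step enlarges the group generated modulo $M$ by the chosen vectors $\alpha(Q)$. For $i<r$, the set $I$ lies in $O(\theta n^{r-i})$ edges of $K_i$. For $i=r$ we have $\alpha=0$, and there are no steps. This proves the claim.

Fix an orbit $\ov f$, and let $\mathcal Q$ be the invariant family of $s$-sets having an edge which reaches $\ov f$. By~\eqref{reach}, $|\mathcal Q|\le|A|\theta^{-1}n^{s-r}\plog$. Each choice is uniform among $\Omega(n^{s-i})$ sets. Hence the conditional probabilities of choosing a member of $\mathcal Q$ add up to
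\[\sum_IO\Big(\frac{\theta n^{r-s}}{|A_I|}\,|\{Q\in\mathcal Q:Q\supseteq I\}|\Big)=O\Big(\frac{\theta n^{r-s}|\mathcal Q|}{|A|}\Big)\le\plog,\]
where $I$ runs over the representatives. By $(*)$, we may assume that the supports of the new relations have multiplicity $\plog$.

\smallskip
\emph{Step 3: Enlarging $\Delta$.} Add to $\Delta$ all candidates $W$ such that no set between $I(W)$ and $W$ is heavy. Discard the values of $\pi$ on the candidate edges which are not added. The result is an invariant complex containing all $i$-sets. It satisfies (iii), because bad sets are heavy. If $W$ is not heavy, then double counting shows that at most $\delta n$ of the sets $W+x$ are heavy. Together with the estimate for candidates this gives (i), and stage $i$ is complete.

\smallskip
After stage $r$, the map $\pi$ is defined on all edges. By Lemma~\ref{rich} and (iii), the induced map on orbits sends $\Lambda$ into $H$. Now form $K$ by selecting each orbit in $\Gamma$ with probability $\theta$, and append $e-\pi(e)$ to $\cR$ for one edge $e$ from each selected orbit. An element of $\Lambda$ supported on $[K]$ is then congruent modulo $H$ to its image under $\pi$, which proves (c). With high probability (a) holds and, by~\eqref{reach} and $(*)$, the multiplicity remains $\plog$. All supports lie in $K\cup K_0\cup\dots\cup K_r$, where every $(r-1)$-set has degree $O(\theta n)$. This gives the bound on the load.
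\end{proof}

We now turn $\cR$ into an absorber, using the anti-edges of~\cite{DP}.

\begin{lem}\label{absorber}
There is a set $\mathcal A$ of colours, disjoint from $[K]$, with at most $\theta n\plog$ elements in each primary test set and at most $2n^{1/5}$ in each other test set, such that the following holds. Let $\mathcal A_0$ be the set of primary colours in $\mathcal A$, and let $L\subseteq[K]$ with $L\in\Lambda$. Then there are $s$-sets $Q_i$ without forbidden subsets such that $\sum\ov{\partial Q_i}=\mathcal A_0+L$, and the secondary colours of their subsets are all different and lie in $\mathcal A$.
\end{lem}

\begin{proof}
Reduce the coefficients of each $R\in\cR$ into $\{0,\dots,M-1\}$, which preserves divisibility, and take $M$ copies of each $R$. For each copy and each edge $e$ in it, counted with its coefficient, form a task with root $e$ and a single $s$-set $P\supseteq e$. Place these tasks by Lemma~\ref{place} with $\beta=1/2$, avoiding the colours in $[K]$. We call $\partial P-e$ an \emph{anti-edge} at $e$. The edges of all the anti-edges lie in distinct orbits.

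Consider the following sets $E$ of edges.
\begin{enumerate}
\item[(i)] For each copy of a relation $R$, take the union of its anti-edges. This is a boundary minus $R$.
\item[(ii)] For any $M$ anti-edges whose roots lie in one orbit, move them by elements of $A$ to a common root $e$ and take the union. This is a boundary minus $Me$.
\end{enumerate}
Each $E$ is divisible and bounded, and each anti-edge takes part in $\plog$ of them. Regard the packings $\cP^\pm(E)$ of Lemma~\ref{gadget} as one task, whose roots are the edges of $E$. Its new edges are exactly those of $\partial\cP^-(E)$. Place these tasks by Lemma~\ref{place}, avoiding $[K]$ and the colours of the first round. Let $\mathcal A$ be the set of colours used in the two rounds.

Given $L$, write $L\equiv\sum m_R\ov R\pmod M$ with $0\le m_R<M$. Declare $m_R$ copies of each $R$, together with their anti-edges, to be \emph{active}. Modulo $M$, the number of active anti-edges with root in $\ov e$ is $1$ if $\ov e\in L$, and $0$ otherwise. For each $\ov e\in L$, take the $s$-set $P$ of one of them. Divide the other active anti-edges into sets of kind (ii). For these sets $E$, and for the sets of kind (i) belonging to inactive copies, take $\cP^+(E)$. For all other $E$ take $\cP^-(E)$. The $s$-sets taken have the required properties.
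\end{proof}

\begin{proof}[Proof of Theorem~\ref{decomp}]
Let $\Gamma'$ consist of the edges of $\Gamma$ whose orbits are not in $[K]\cup\mathcal A$. Call a set of size $s$ or $s+r$ \emph{clean} if its subsets of sizes $r,\dots,s$ are not forbidden, have pairwise disjoint sets of colours, and have no colour in $[K]\cup\mathcal A$. For $e\in\Gamma'$, a proportion $1-o(1)$ of the sets of either size which contain $e$ are clean.

We first regularize, as in~\cite[Lemma\,6.3]{GKLO}. For an edge $e$ in an $(s+r)$-set $Z$, Proposition~\ref{integral} gives a rational combination $\psi_{e,Z}$ of $s$-subsets of $Z$ with $\partial\psi_{e,Z}=e$. By averaging, we take these combinations to be bounded and compatible with all permutations of $Y$. Let $N=\binom{n-r}{s-r}$, and let $d(e)$ be the number of clean $s$-sets containing $e$. Give each clean $s$-set weight $1$. Then add, for each $e\in\Gamma'$, the average of $(N-d(e))\psi_{e,Z}$ over the clean sets $Z\supseteq e$. An $s$-set is affected by $O(n^r)$ pairs $(e,Z)$, each contributing $o(n^{-r})$. We thus obtain invariant weights $w(Q)=1+o(1)$ on the clean $s$-sets, with sum exactly $N$ at each $e\in\Gamma'$.

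Let $D=n^{1/10}$, and select each orbit of clean $s$-sets $Q$ independently with probability $Dw(Q)/N$. The orbits having the colour $\ov e$ correspond bijectively to the clean $s$-sets containing $e$. So with high probability each $\ov e\in[\Gamma']$ belongs to $D\pm D^{2/3}$ selected orbits.

Say that two orbits \emph{conflict} if they share a secondary colour or two primary colours. By (C3) and (C1), a secondary colour, or a pair of primary colours, belongs to $O(n^{s-r-1})$ orbits. With high probability it therefore belongs to $O(\log^2n)$ selected orbits, and the selected orbits use $O(D)$ secondary colours of each test set. Fix $\ov e$ and reveal the orbits with colour $\ov e$ first. Count the selected orbits which conflict with an earlier selected orbit of colour $\ov e$. As long as at most $2D$ of the latter have appeared, the conditional expectations add up to $O(D^2/n)$, so with high probability the count is $O(\log^2n)$. Hence deleting all selected orbits which conflict with another one removes only $O(\log^4n)$ orbits at each $\ov e$.

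The remaining orbits form a $\binom sr$-uniform hypergraph on $[\Gamma']$, with degrees $D\pm2D^{2/3}$ and codegrees at most $1$. For each primary test set, weight a hyperedge by the number of its vertices in that set. By Proposition~\ref{nibble}, some matching leaves only $O(n^{1-\eta})$ vertices of each primary test set uncovered.

For a representative $e$ of each uncovered orbit, form a task with root $e$ and one $s$-set. Allow the proper placements whose new edges lie in $K$ and which use no secondary colour of $\mathcal A$ or of the matching. By Lemma~\ref{relations}\,(a), we may apply Lemma~\ref{place} with $\beta=\theta^{2^s}=n^{-\eta/16}$ and $\lambda=n^{-\eta/2}$.

The orbits still uncovered now form a set $\mathcal A_0+L$ with $L\subseteq[K]$, and this lies in $\Lambda$ because $[\Gamma]$ does. Lemma~\ref{absorber}, applied to the empty set, gives $\mathcal A_0\in\Lambda$. Hence $L\in\Lambda$, and a second application completes the decomposition. Altogether $O(n^{1/5})$ secondary colours of each test set have been used.
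\end{proof}

\section{The Case with Group of Automorphisms $PGL(2,q)$}\label{PGL}

Let $X=GF(q)\cup\{\infty\}$ and $v=q+1$, with $q$ large in terms of $t$ and $k$. We use Dickson's description of the subgroups of $PGL(2,q)$ freely (see~\cite[Ch.\,II,\,\S8]{Hup}). A subgroup of order prime to $q$ is cyclic, dihedral, $A_4$, $S_4$ or $A_5$. If it is cyclic and non-trivial, its normalizer is dihedral of order $2(q\pm1)$. If it is non-cyclic and of bounded order, its normalizer is bounded.

Let $S\le PGL(2,q)$ have order $\sigma\le24$ prime to $q$. A \emph{pencil} for $S$ is a family of $t$-sets
\[T(x)=U\cup Rx\quad(x\in X),\qquad\text{where }U\subseteq X,\ \emptyset\ne R\subseteq S,\ |U|+|R|=t.\]
We ignore the boundedly many $x$ with $|T(x)|<t$. Before the proof of part (1), we show that pencils have no unexpected projective equivalences.

\begin{lem}\label{rigid}
Let $T_i(x)=U_i\cup R_ix$ $(i=1,2)$ be pencils for $S$, and assume one of the following:
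\begin{enumerate}
\item[(a)] $t\ge2\sigma+3$;
\item[(b)] $t\ge\sigma+3$, and some point $x_0$ over the algebraic closure has a stabilizer in $S$ of order $m$ with $2\le m<t/2$, and an $S$-orbit disjoint from $U_1\cup U_2$;
\item[(c)] $t=24$, $S\cong S_4$, and all points of $U_1\cup U_2$ have trivial stabilizer in $S$.
\end{enumerate}
Then, for all but boundedly many $x$, every $g\in PGL(2,q)$ with $gT_1(x)=T_2(x)$ lies in $S$. Moreover, each orbit of $PGL(2,q)$ contains $T_1(x)$ for only boundedly many $x$.
\end{lem}

\begin{proof}
Label the points of $T_i(x)$ by $U_i\cup R_i$, and fix the bijection $\varphi$ of labels induced by $g$. Suppose that $\varphi$ sends three elements of $U_1$ into $U_2$. Then $g$ does not depend on $x$. For $a\in R_1$, the point $gax$ is either a fixed element of $U_2$ or of the form $a'x$ with a fixed $a'\in R_2$. If this holds for three values of $x$, then $g=a'a^{-1}\in S$. This proves the first assertion in case (a).

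In the other cases we may assume that $\varphi$ occurs for so many $x$ that it preserves cross-ratios as rational functions of $x$. Let $x_0$ be a point as in (b). A \emph{cluster} is an intersection of $R_i$ with a coset $aS_{x_0}$ which has at least two elements. In a suitable coordinate, the difference of two points of $T_i(x)$ has a simple zero at $x_0$ if their labels lie in one cluster, and is non-zero there otherwise.

Call a partition of the labels into two parts of size at least $2$ a \emph{split} if
\[\frac{(y-y')(z-z')}{(y-z)(y'-z')}\]
vanishes at $x_0$ whenever $y,y'$ are distinct points of one part and $z,z'$ are distinct points of the other. A cluster and its complement form a split. Conversely, one part of a split must lie in a cluster. It is the whole cluster, as otherwise we could take $z$ inside the cluster and $z'$ outside. Since $\varphi$ preserves splits and $2m<t$, it maps clusters onto clusters.

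Let $c$ be the number of labels in clusters, which is the same on both sides. The other elements of $R_i$ lie in distinct cosets without clusters, so there are at most $(\sigma-c)/m$ of them. Hence $\varphi$ sends at least
\begin{equation}\label{count}
t-c-2(\sigma-c)/m
\end{equation}
elements of $U_1$ into $U_2$. In case (b) this is at least $t-\sigma\ge3$.

In case (c), suppose first that $|R_1|\le19$. Take $m=4$; then~\eqref{count} equals $(24-c)/2>2$. If $|R_1|\ge20$, fix $a\in R_1$. At least two of the six transpositions $\iota$ satisfy $a\iota\in R_1$. Taking for $x_0$ a fixed point of $\iota$, so that $m=2$, we find $\varphi(a)\in R_2$ and $\varphi(a\iota)=\varphi(a)\iota$. Thus $g$ agrees with $\varphi(a)a^{-1}$ on three points, and $g\in S$.

For the last assertion it suffices that some cross-ratio of $T_1(x)$ is not constant. This is clear if $|U_1|\ge3$. Otherwise we are in case (c), and there is a split.
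\end{proof}

We now prove part (1) of the Main Theorem. Let $q$ be prime and $G=PGL(2,q)$.

\bigskip
\emph{Case} (1): $t\in\{4,6,8,12\}$.
\medskip

Here $m=t/2$ divides $q-1$ or $q+1$. Let $Z$ be a cyclic subgroup of $G$ of that order $q\mp1$, with generator $x$, and let $Z_m$ be its subgroup of order $m$. Identify $Z$ with its regular orbit, which misses at most two points. Every map $z\mapsto c/z$ with $c\in Z$ is induced by an element of $G$.

Suppose that a $G$-invariant design exists. The block $B$ containing $Z_m\cup xZ_m$ is invariant under $Z_m$. As $k>t+2$, it contains a third coset $wZ_m$. The maps $z\mapsto w/z$ and $z\mapsto xw/z$ fix the $t$-subsets $Z_m\cup wZ_m$ and $xZ_m\cup wZ_m$ of $B$, respectively. Hence both fix $B$, and so does multiplication by $x$. Therefore $k\ge q-1$, which leaves only finitely many $q$.

\bigskip
\emph{Case} (2): $t\notin\{4,6,8,12\}$.
\medskip

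Now either $t\nmid24$ or $t=24$. We choose $q$, describe the possible stabilizers of $t$-sets, and then cover the $t$-sets in order of decreasing symmetry.

\smallskip
\emph{The choice of $q$.} We require
\[q\equiv\begin{cases}11\pmod{72}&\text{if }t\ne24,\\43\pmod{72}&\text{if }t=24,\end{cases}\]
and $q\equiv2\pmod\ell$ for all primes $\ell$ with $5\le\ell\le t$. Then the stabilizer in $G$ of any $t$-set has order dividing $24$.

Let $\ell>t$ be a prime dividing $k-i$ for some $i$ with $0\le i<t$. This $i$ is unique; let $\ell^a\parallel k-i$. Put $D=\gcd(t-i,24)$, and let $u=u_\ell$ be the largest integer less than $t$ with $u\equiv v\pmod D$. Then $u\ge t-D\ge i$. Also $u\ge3$: for $t=24$ we have $u\ge20$, while for $t\nmid24$ we have $D<t$, and one of $4$, $D$, $12$ is an integer in $[3,t-1]$ congruent to $v$ modulo $D$. We require
\begin{equation}\label{cong}
v\equiv u_\ell\pmod{\ell^a}
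\end{equation}
for each such $\ell$. In particular $\ell\nmid|G|=v(v-1)(v-2)$. By Dirichlet's theorem, infinitely many primes $q$ satisfy all these conditions.

\smallskip
\emph{Types.} Let $S\le G$ have order $\sigma\mid24$, and let $X_S$ be the set of points with non-trivial stabilizer in $S$. A \emph{type} is a pair $(S,F)$, where $F\subseteq X_S$ is $S$-invariant and $|F|\equiv t\pmod\sigma$. The type of a $t$-set $T$ is $(G_T,T\cap X_{G_T})$. There are boundedly many conjugacy classes of types. For a type $(S,F)$ we put
\[r=\frac{t-|F|}\sigma,\qquad s=\frac{k-|F|}\sigma.\]

Call an $S$-orbit of length $\sigma/2$ a \emph{half-orbit}. As $q\equiv3\pmod4$, involutions with fixed points lie outside $PSL(2,q)$. So $S$ contains at most $\sigma/2$ of them, and there are at most two half-orbits. If $t\ne24$, the half-orbits make up $X_S$. If $t=24$, then $X_S$ also contains the points fixed by elements of order $3$. There are fewer than $\sigma/2$ such points, unless $S$ is $C_3$ or $A_4$, in which case there are fewer than $\sigma$ and no half-orbits. None of them lies in $F$, since $3\mid|F|$. We record five consequences.

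\begin{itemize}
\item[(T1)] $F$ is a union of half-orbits. We have $|X_S\setminus F|<\sigma$, unless $F=\emptyset$ and there are two half-orbits, in which case $\sigma\le|X_S|<2\sigma$.
\item[(T2)] If $S$ has an element of order $m\ge3$, then $t\ge3m$.
\item[(T3)] Either $t\ge3\sigma/2$, or $t=24$, $S\cong S_4$ and $F=\emptyset$. If $\sigma\ge3$, then $t\ge9$.
\item[(T4)] We have $r\ge1$, and $r\ge2$ if $S$ is cyclic.
\item[(T5)] Lemma~\ref{rigid} applies to any two pencils for $S$ with $U_i\cap X_S\subseteq F$.
\end{itemize}

For (T2), note that $m\le6$ if $t=24$. Otherwise the element generates a semi-regular group, so $m$ divides both $t$ and $12$, while $t\nmid24$. Property (T3) holds because $\sigma\mid2t$, and because for $t=24$ there is no element of order $12$ and $S_4$ has at most one half-orbit. Then (T4) follows.

For (T5), use case (a) of the lemma if $\sigma=1$ or $\sigma=|F|=2$; in the latter event $t$ is even and hence at least $10$. Use case (c) if $t=\sigma=24$. In all other cases $t\ge\sigma+3$ by (T3). Moreover, some non-identity element of $S$ has a fixed point outside $F$ over the algebraic closure, because $|F|\le\sigma$, a non-cyclic $S$ has $\sigma+2$ such fixed points, and $F=\emptyset$ for cyclic $S$ with $\sigma\ge3$. So case (b) applies by (T2). We call the pencils in (T5) the pencils \emph{of type} $(S,F)$.

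\smallskip
\emph{The induction.} We treat the conjugacy classes of types in order of decreasing $\sigma$, and for equal $\sigma$ in order of decreasing $|F|$. We maintain a $G$-invariant family of blocks of size $k$, no two of which share $t$ points, such that
\begin{itemize}
\item[(P1)] every $t$-set of a treated type is covered, that is, lies in a block;
\item[(P2)] every pencil of every type contains $O(q^{1/2})$ covered $t$-sets of untreated type.
\end{itemize}
Initially the family is empty. When all types have been treated, it is the required design.

Let $(S,F)$ be the next type. Let $Y$ be the set of regular $S$-orbits on $X$, so that $n=|Y|=(v-|X_S|)/\sigma$. Let $A=N_G(S)_F/S$. For $J\subseteq Y$, write $J^*$ for the union of $F$ and the orbits in $J$. For $r\le|J|\le s$, let $\cT(J)$ be the family of $t$-subsets of $J^*$ which meet every orbit in $J$. For an edge $e$ we have $\cT(e)=\{e^*\}$.

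If $|J|>r$, the colours of $J$ are the $G$-orbits of the members of $\cT(J)$. We forbid $J$ if a member of $\cT(J)$ is already covered, or if an element of $G\setminus S$ maps a member of $\cT(J)$ to a member of $\cT(J)$. For each pencil of each type, the $G$-orbits which it meets form a test set.

We check the hypotheses of Theorem~\ref{decomp}. Condition (A1) holds for $S=1$ because $G$ is sharply $3$-transitive. For cyclic $S\ne1$ it holds because $A$ has bounded point stabilizers and $r\ge2$. For non-cyclic $S$, the group $A$ is bounded.

For fixed $J$ and variable $x$, the members of $\cT(J+x)$ run through boundedly many pencils of type $(S,F)$. Elements of $S$ do not change the set of orbits which a $t$-set meets. So (A2), (C1) and (C2) follow from Lemma~\ref{rigid}.

The same lemma shows that the second reason for forbidding $J+x$ applies to only boundedly many $x$. For the other $x$, each $T\in\cT(J+x)$ has $G_T\le S$ and $T\cap X_S\subseteq F$. Thus $T$ has type $(S,F)$ if $|J+x|=r$, and a later type if $|J+x|>r$. Now (F) follows from (P2). By (P1), the set $\Gamma$ consists precisely of the edges $e$ for which $e^*$ is not yet covered. The next two lemmas supply the remaining hypotheses.

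\begin{lem}\label{C3}
Condition {\rm(C3)} holds.
\end{lem}

\begin{proof}
For $S=1$ there are no colours, so let $\sigma\ge2$. Fix a $t$-set $T$ and $j>r$. The number of $A$-orbits of $j$-sets which have the $G$-orbit of $T$ as a colour is at most the number of conjugates $(S',F')$ of $(S,F)$ such that $T$ meets exactly $j$ regular $S'$-orbits and $T\cap X_{S'}\subseteq F'$. We must show that there are $O(q^{j-r-1})$ such groups $S'$.

Let $\sigma=2$; then $t\ge r+3$. The involution of $S'$ satisfies $t-j$ conditions on disjoint subsets of $T$, each saying that it fixes a point or interchanges two points. There are $O(q^2)$ involutions in all, $O(q)$ satisfying one such condition, and $O(1)$ satisfying two. This suffices.

Let $\sigma\ge3$, so that $t\ge9$. For $j\ge r+4$ use $|G|=O(q^3)$. If $j=r+3$, then $j<t$, so $T$ has a point in $X_{S'}$ or two points in one $S'$-orbit. This leaves $O(q^2)$ conjugates.

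Now let $j\le r+2$. Let $S''$ be the group generated by the $g\in S'$ with $|gT\cap T|\ge3$, and let $h=|S''|$. Only boundedly many $g\in G$ satisfy this inequality, so there are boundedly many possibilities for $S''$. The orbits $O$ of $S'$ which meet $T$ have total length at most $t+(j-r)\sigma$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\frac{\sigma t^2}{t+(j-r)\sigma}\le\sum_O\frac{\sigma|T\cap O|^2}{|O|}=\sum_{g\in S'}|gT\cap T|\le ht+2(\sigma-h).
\end{equation}
If $h=1$, this gives $\sigma<(1+2\sigma/t)^2$, which is impossible by (T3). So $S''\ne1$, and $O(q)$ conjugates of $S$ contain $S''$. Only $O(1)$ do if $S$ is cyclic or $S''$ is not.

It remains to exclude the possibility that $j=r+1$ and $S''$ is a proper cyclic subgroup of $S'$. Then $h\le\sigma/2$, and~\eqref{CS} gives $2t^2\le(t+2)(t+\sigma)$. By (T3), $(t,\sigma)=(24,24)$ or $(9,6)$. In the first case $h\le4$, contrary to~\eqref{CS}. In the second, \eqref{CS} forces $h=3$ and equality on the right. So $T$ is $S''$-invariant, and $|gT\cap T|=2$ for $g\in S'\setminus S''$. But $gT\cap T$ is invariant under the semi-regular group $S''$ of order $3$, a contradiction.
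\end{proof}

\begin{lem}\label{lattice}
We have $[\Gamma]\in\Lambda$.
\end{lem}

\begin{proof}
By Proposition~\ref{integral}, the order of $[\Gamma]$ modulo $\Lambda$ divides the product of the numbers
\[\binom{s-j}{r-j}=\prod_{b=1}^{r-j}\Big(1+\frac{s-r}b\Big)\qquad(0\le j<r).\]
These are congruent to $1$ modulo $t!$. So let $\ell>t$ be a prime dividing one of them. Then $\ell\mid s-j_0$ for a unique $j_0$ with $0\le j_0<r$. Put $i=|F|+j_0\sigma$, so that $k-i=\sigma(s-j_0)$, and let $a$ and $u$ be as in~\eqref{cong}. The $\ell$-part of $\binom{s-j}{r-j}$ is $\ell^a$ for $j\le j_0$, and $1$ for $j>j_0$. Since $\ov\Gamma=|A|\,[\Gamma]$ and $\ell\nmid|A|$, it suffices to show that $\ell^a$ divides the degree in $\Gamma$ of every $j$-set with $j\le j_0$.

As $\sigma\mid t-i$, we have $u\equiv v\equiv|X_S|\pmod\sigma$. Thus $j_1=(u-|X_S|)/\sigma$ is an integer, and
\[n\equiv j_1\pmod{\ell^a},\qquad j_0\sigma\le j_1\sigma+|X_S\setminus F|<r\sigma.\]
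A block $B$ which covers some $e^*$ is $S$-invariant, and $(S,B\cap X_S)$ is a type with $B\cap X_S\supseteq F$. The blocks with $B\cap X_S=F$ remove from the set of all edges the boundaries of some $s$-sets. This does not change the degrees in question modulo $\ell^a$.

Suppose that $|X_S\setminus F|<\sigma$. Then there are no other blocks to consider, and $j_0\le j_1\le r-1$. The degree is congruent to $\binom{n-j}{r-j}$, whose numerator has the factor $n-j_1$.

Otherwise, by (T1), $F=\emptyset$ and $j_0-1\le j_1\le r-2$. The other blocks meet $X_S$ in the union $F'$ of the two half-orbits. Every $t$-set consisting of $F'$ and $r-1$ regular orbits has a treated type. Hence these blocks induce $(s-1)$-subsets of $Y$ which cover each $(r-1)$-subset exactly once. The degree is therefore congruent to
\[\binom{n-j}{r-j}-\frac{\binom{n-j}{r-1-j}}{\binom{s-1-j}{r-1-j}}\binom{s-1-j}{r-j}=\binom{n-j}{r-1-j}\,\frac{n-s+1}{r-j}.\]
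If $j_1=j_0-1$, then $\ell^a\mid n-s+1$. If $j_1\ge j_0$, then the numerator of the last binomial coefficient has the factor $n-j_1$.
\end{proof}

Theorem~\ref{decomp} now gives $s$-sets $Q_1,\dots,Q_b$, and we add the $G$-orbits of the $k$-sets $Q_i^*$ as blocks. Each $t$-subset of $Q_i^*$ lies in $\cT(J)$ for a unique $J\subseteq Q_i$. It was not covered before, because $J$ is not forbidden.

We check that two distinct new blocks share no $t$-set. Suppose that $g\in G$ maps $T\in\cT(J)$ to $T'\in\cT(J')$, where $J\subseteq Q_i$ and $J'\subseteq Q_{i'}$. Comparing types, we see that $J$ and $J'$ are both edges or both larger. If they are edges, then $g\in N_G(S)_F$, and part (a) of the theorem gives $(i,J)=(i',J')$. If they are larger, part (b) gives the same. As $J$ is not forbidden, $g\in S$, and so $gQ_i^*=Q_{i'}^*$, as required.

Property (P1) is preserved by part (a). A newly covered $t$-set of untreated type has as its $G$-orbit a colour which occurs on some $Q_i$. So (P2) is preserved by part (c) and the last assertion of Lemma~\ref{rigid}. This completes the induction, and with it the proof of part (1).

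\section{The Case with Group of Automorphisms $PSL(2,q)$}\label{PSL}

In this section $G=PSL(2,q)$, $t=5$ and $k=6$. We first show that the conditions in part (2) are necessary (for prime $q$, cf.~\cite{LW}). The usual divisibility conditions say that $q$ is odd, $q\not\equiv1\pmod3$ and $q\not\equiv4\pmod5$. Suppose that $q\equiv1\pmod4$. Then $z\mapsto-z$ and $z\mapsto1/z$ lie in $G$. Choose $y\ne0$ with $y^4\ne1$. The blocks through $\{0,\pm1,\pm y\}$ and $\{1,0,\infty,y,1/y\}$ are fixed by these two maps, respectively. So they are $\{0,\infty,\pm1,\pm y\}$ and $\{0,\infty,\pm1,y,1/y\}$. These are distinct and share five points, a contradiction.

From now on let $q$ be large and satisfy the three conditions. Then $G$ is $2$-transitive and $3$-homogeneous. Involutions fix no point, and elements of order $3$ fix at most one. Hence the stabilizer of a $5$-set has order $1$ or $5$. Let $\Lambda$ be as in Section~\ref{general}, for $G$ acting on $X$ and $(r,s)=(5,6)$. Among the $G$-invariant vectors modulo $2$, let $\cN$ be the subspace spanned by the sums $\sum_{g\in G}g\,\partial Q$.

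\begin{lem}\label{criterion}
Let $\Gamma$ be a $G$-invariant family of $5$-sets. If the number of its orbits is divisible by $3$ and its reduction modulo $2$ lies in $\cN$, then $[\Gamma]\in\Lambda$.
\end{lem}

\begin{proof}
Let $V$ be the group of all vectors modulo the divisible ones. The quotient of the free Abelian group on the orbits by $\Lambda$ is the group $V_G$ of coinvariants. By definition, the class of a vector in $V$ is determined by the degrees of the $i$-sets modulo $6-i$. We consider the three primary components in turn.

The $5$-component is the module of functions $X\to GF(5)$ with sum zero. It is spanned by the differences of two points, and two points can be interchanged by $G$. So its coinvariants vanish.

Let $M_i$ be the permutation module on $i$-sets over $GF(3)$. The $3$-component is the image $W$ of the inclusion map $M_5\to M_3$. By Wilson~\cite{Wi90}, the $p$-rank of the inclusion matrix of $a$-sets against $b$-sets, for $a\le\min(b,v-b)$, is the sum of $\binom vi-\binom v{i-1}$ over those $i\le a$ with $p\nmid\binom{b-i}{a-i}$. Hence the sequence
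\[0\to W\to M_3\to M_2\to GF(3)\to0\]
is exact. The module $M_2$ is projective, as the stabilizer of a pair has order $q-1$. Since $G$ is perfect with Schur multiplier of order $2$, we have $H_2(G,GF(3))=0$. It follows that $W_G$ embeds in $(M_3)_G=GF(3)$. Each orbit of $5$-sets has image $\binom53\equiv1$, so $[\Gamma]$ has image $0$.

As stabilizers of $5$-sets have odd order, the map $\ov e\mapsto\sum_gge$ shows that the second hypothesis means $[\Gamma]\in2V_G$. Twice the $2$-component of $V$ is a quotient of the space $E$ of graphs on $X$, added modulo $2$, which is spanned by the complete graphs on five points. So it remains to show that $E_G=0$.

A complete graph on five points is the sum of its ten triangles. Conversely, the sum of two triangles with a common side is a $4$-cycle, and this is a sum of four complete graphs on five points. So $E$ is spanned by the sums of two triangles, that is, by the $g\tau+\tau$ for one fixed triangle $\tau$. The map $g\mapsto g\tau+\tau$ induces a homomorphism $G\to E_G$, which is trivial because $G$ is perfect. Hence $E_G=0$.
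\end{proof}

To arrange the condition modulo $2$ we use blocks fixed by an involution $\alpha\in G$. Let $Y$ be the set of orbits of $\alpha$. The dihedral group $A=C_G(\alpha)/\langle\alpha\rangle$ acts regularly on $Y$. For a $3$-subset $\tau$ of $Y$, let $\tau^*$ be the corresponding $6$-subset of $X$, and put
\[f(\tau)=\sum_{g\in G/\langle\alpha\rangle}g\,\partial\tau^*\pmod2.\]
This depends only on the $A$-orbit of $\tau$.

\begin{lem}\label{parity}\leavevmode
\begin{enumerate}
\item[(a)] Modulo $2$, the sum of all $5$-sets is a sum of vectors $f(\tau)$.
\item[(b)] There is a family $\Theta$ of $3$-subsets of $Y$, whose pairs form a list of bounded multiplicity with respect to $A$, such that the $f(\tau)$ with $\tau\in\Theta$ span all the $f(\tau)$ modulo $\cN$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) All involutions of $G$ are conjugate, and $3$-subsets of $Y$ have stabilizers of odd order in $A$. So the sum of $f(\tau)$ over representatives of the $A$-orbits equals the sum of $\partial Q$ over all pairs consisting of an involution of $G$ and a $6$-set $Q$ which it fixes. The coefficient of a $5$-set is the number of involutions of $G$ which act as a double transposition on one of its five $4$-subsets. The three double transpositions of a $4$-set generate a four-group in $PGL(2,q)$, so one or three of them lie in $G$. Hence the coefficient is odd.

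(b) Let $Z\subseteq X$ be the union of four members of $Y$, and let $Z_0$ contain one point of each. Modulo $2$, the $6$-sets $Z\setminus\{y,z\}$ with $y\in Z_0$ and $z\in\alpha Z_0$ have total boundary zero. Four of them are the sets $\tau^*\subseteq Z$, and the others are interchanged in pairs by $\alpha$. Hence the sum of these four vectors $f(\tau)$ lies in $\cN$. Such sums of four triangles generate all relations between triangles modulo $2$. So a sum of vectors $f(\tau)$ depends, modulo $\cN$, only on the sum of the triangles $\tau$ as a graph on $Y$.

Two involutions generating $A$ define an $A$-invariant cycle through all points of $Y$. For each orbit of pairs at distance at least $2$ on this cycle, put into $\Theta$ a representative pair together with a middle point of a shortest arc joining it. There are at most two orbits for each distance, so the multiplicity is bounded. Modulo the images of these triangles under $A$, every pair equals a shortest arc joining its points. Hence every triangle equals either $0$ or the whole cycle. It remains to add to $\Theta$ one triangle which cuts the cycle into three nearly equal arcs.
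\end{proof}

We now choose the blocks with non-trivial stabilizer, in three steps. The orbit of a $6$-set $B$ covers no $5$-set twice provided that every element of $G$ which maps a $5$-subset of $B$ into $B$ fixes $B$.

\smallskip
(i) \emph{Blocks fixed by elements of order $5$.} A $5$-set with non-trivial stabilizer exists only if $q\equiv1\pmod5$. Such sets then form one orbit, that of the group $\langle\zeta\rangle$ of fifth roots of unity, since the stabilizer of $\{0,\infty\}$ is transitive on $GF(q)^*$. Each point of such a set is fixed by an involution of $PGL(2,q)$ which preserves the set. The set $\{\infty,\zeta,\zeta^2,\zeta^3,\zeta^4\}$ is not in this orbit, because a map $z\mapsto c-z$ preserving it would force $\zeta^4=1$. Hence, if $q\equiv1\pmod5$, we may take the orbit of $\langle\zeta\rangle\cup\{\infty\}$ as blocks. In all cases $G$ now acts freely on the uncovered $5$-sets.

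\smallskip
(ii) \emph{Blocks fixed by elements of order $3$.} Let $\omega\in G$ have order $3$, and let $O$ be one of its orbits of length $3$. Consider $T(x)=O\cup\{x,\omega x\}$. At a fixed point of $\omega$ over the algebraic closure, the only split, in the sense of the proof of Lemma~\ref{rigid}, separates $O$ from $\{x,\omega x\}$. As in that proof, for all but boundedly many $x$ the stabilizer of $T(x)$ in $PGL(2,q)$ lies in $\langle\omega\rangle$, and so is trivial.

The set $B=O\cup\langle\omega\rangle x$ is a regular orbit of a dihedral subgroup of order $6$ of $PGL(2,q)$. This subgroup therefore contains every element which maps a $5$-subset of $B$ into $B$. So either $|G_B|=3$ and the orbit of $B$ covers two orbits of $5$-sets, or $|G_B|=6$ and it covers one. Each orbit of $5$-sets arises for boundedly many $x$. Hence there are two such sets $B$ of the same kind whose orbits share no $5$-set with each other or with the blocks in (i). Taking none, one or both of them, we make the number of uncovered orbits divisible by $3$.

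\smallskip
(iii) \emph{Blocks fixed by involutions.} Modulo $2$, the family of $5$-sets covered by an orbit from (i) or (ii) lies in $\cN$ if the block stabilizer has odd order, and has the form $f(\tau)$ if that order is $6$. By Lemma~\ref{parity}, the family of uncovered $5$-sets is congruent modulo $\cN$ to $\sum_{\tau\in\Theta'}f(\tau)$ for some $\Theta'\subseteq\Theta$. We replace each $\tau\in\Theta'$ by the three triangles which join its sides to a new point. This does not change the sum modulo $\cN$.

To choose the new points, we apply Lemma~\ref{place}, in the form of Remark~\ref{secondary}, to $A$ acting on $Y$ with $(r,s)=(2,3)$. The colours of $\tau$ are the $G$-orbits of the $5$-subsets of $\tau^*$. We forbid $\tau$ if one of these subsets is covered, or is mapped into $\tau^*$ by an element of $G\setminus\langle\alpha\rangle$. For each $4$-subset $I$ of $X$, the orbits of the sets $I+x$ form a test set. Conditions (C1) and (C2) and the bound in (F) follow from Lemma~\ref{rigid}\,(b). Condition (C3) holds because only boundedly many involutions have two orbits within a given $5$-set.

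We take the $G$-orbits of the resulting sets $\tau^*$ as blocks. Each of them covers exactly the three orbits of $5$-sets which make up $f(\tau)$, and no $5$-set is covered twice. Every $4$-set now lies in $O(q^{1/5})$ covered $5$-sets.

\smallskip
The family $\Gamma$ of uncovered $5$-sets satisfies both hypotheses of Lemma~\ref{criterion}, so $[\Gamma]\in\Lambda$. We apply Theorem~\ref{decomp} to $G$ acting on $X$, with $(r,s)=(5,6)$, with no colours, and with the covered $5$-sets forbidden. Condition (A1) holds because $G$ is $2$-transitive and only the identity fixes three points. Condition (A2) is Lemma~\ref{rigid}\,(a) with $S=1$. The orbits obtained complete a $G$-invariant $5$-$(q+1,6,1)$ design.

\medskip
\noindent The Main Theorem is now proved.

\end{document}
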